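# Logarithmic and polynomial lower bounds for the non-random fluctuation in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider first-passage percolation on $\mathbb Z^d$, $d\ge2$, with a useful weight distribution of finite mean and time constant $g$. We prove that $\mathbb ET(0,x)-g(x)\ge c\log(1+|x|)$ for every $x$. In the plane we prove that $\mathbb ET(0,x)-g(x)\ge c|x|^{1/5}$ in every direction in which the limit shape is curved. Such a direction always exists. The previous bounds were $(\log\log|x|)^{1/d}$ along particular sequences and, in the plane under additional hypotheses, $\sqrt{\log|x|}$.

## 1. Introduction

Give the edges of $\mathbb Z^d$, $d\ge 2$, i.i.d. nonnegative weights $\tau_e$ with law $F$. The passage time $T(\pi)$ of a walk $\pi$ is the sum of its weights, counted with multiplicity, and $T(u,v)$ is the infimum over walks from $u$ to $v$. We write $|\cdot|$ for the $\ell^1$ norm and $\|\cdot\|$ for the Euclidean norm.

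Let $F^-$ be the minimum of the support of $F$. Following [BK], $F$ is *useful* if $\mathbb P(\tau_e=F^-)<p_c(d)$ when $F^-=0$, and $\mathbb P(\tau_e=F^-)<\vec p_c(d)$ when $F^->0$. These are the critical values of bond percolation and oriented bond percolation. Every continuous law is useful. **Throughout, we assume only that $F$ is useful and $\mathbb E\tau_e<\infty$.**

Let $g(x)=\lim_{t\to\infty}\mathbb ET(0,[tx])/t$ be the time constant, where $[\cdot]$ is the coordinatewise integer part. The *non-random fluctuation* is
$$D(x)=\mathbb ET(0,x)-g(x)\ge0,\qquad x\in\mathbb Z^d .$$

### Previous results

Alexander [A] proved $D(x)=O(|x|^{1/2}\log|x|)$ under an exponential moment condition. In the plane, $D(x)$ is conjectured to have order $|x|^{1/3}$. The best lower bounds known to us are the following.

* Nakajima [N] proved $D(x)\ge c$ for all $x\neq0$. Assuming $\mathbb E[\tau_e^2(\log\tau_e)_+]<\infty$, he also proved $D(x_n)\ge c(\log\log n)^{1/d}$ along some sequence with $|x_n|=n$. The sequence can be chosen to approach any direction in which the limit shape is touched from inside by a Euclidean ball.
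* For $d=2$, Haßler [H] proved $D(x)\ge c\sqrt{\log|x|}$ for all $x\ne0$. He assumes that $F$ is absolutely continuous with an exponential moment, and that the limit shape is not a polygon with at most 40 sides. He notes that higher dimensions need new methods, and he outlines a possible route to $|x|^{1/128}$ under an unproved uniform curvature assumption.

For the *random* fluctuations in the plane, polynomial lower bounds in suitable directions are known [NP, C, BC]. The result of [ADH] that transfers such bounds to $D$ assumes that a fluctuation exponent exists in a strong sense, which is unproved.

### New results

**Theorem 1.** *For every $d\ge2$ there is $c=c(d,F)>0$ such that*
$$D(x)\ge c\log(1+|x|)\qquad\text{for all }x\in\mathbb Z^d .$$

For $x\in\mathbb R^2\setminus\{0\}$, let $x^\perp$ be a Euclidean unit vector orthogonal to $x$, and put
$$\omega_x(s)=g(x+sx^\perp)+g(x-sx^\perp)-2g(x).$$
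By convexity, $\omega_x$ is nonnegative and nondecreasing on $[0,\infty)$. Call a Euclidean unit vector $\theta$ *curved* if $\liminf_{s\downarrow0}\omega_\theta(s)/s^2>0$.

**Theorem 2.** *Let $d=2$. There is $c=c(F)>0$ such that, for all $x\in\mathbb Z^2\setminus\{0\}$ and $s\ge1$,*
$$D(x)\ge c\min\Big\{\omega_x(s),\ \sqrt{|x|/s}\Big\}.$$

**Corollary 3.** *Let $d=2$. If $\theta$ is curved, there is $c_\theta>0$ such that $D(x)\ge c_\theta|x|^{1/5}$ for all $x\in\mathbb Z^2$ within distance $2$ of the ray $\mathbb R_+\theta$. A curved direction always exists. In particular,*
$$\max_{|x|=n}D(x)\ge c\,n^{1/5}\qquad\text{for every }n\ge1 .$$

Theorem 1 improves the rates in [N] and [H] under weaker hypotheses. For $d\ge3$ it also appears to be the first proof that $D$ diverges in every direction. We know of no earlier unconditional polynomial lower bound on $D$. We do not reach the conjectured exponent $1/3$, and we do not identify the curved directions.

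### Methods and credit

Suppose that $D(x)$ is small, and let $n=|x|$. Then most geodesics from $u$ to $u+x$ are almost optimal routes towards a distant half-space. There is one such geodesic for each vertex $u$, and each has more than $n$ vertices. They therefore overlap heavily, and one can switch between them. We show that two switches, made in independent regions, reach at least $e^{-C(D(x)+1)}n^{13/12}$ vertices almost optimally, on average. A local modification argument bounds the same number by $e^{C(D(x)+1)}n$. This gives Theorem 1.

For Theorem 2, we concatenate these geodesics into parallel lanes, and let $W$ be the largest separation at which two lanes meet with probability bounded below. Changing lanes shows that $D(x)\gtrsim\omega_x(cW)$. Comparing two lanes between meeting points shows that $D(x)\gtrsim\sqrt{n/W}$.

Several ingredients come from earlier work. The local lowering of weights follows [BK] and [N]. The stationary cocycle is constructed as by Damron and Hanson [DH]. The square-sum bound (9) is a variant of an estimate of Dembin, Elboim and Peled [DEP], which we prove here for our class of weights. The balance that produces the exponent $1/5$ is the one used for random fluctuations by Newman and Piza [NP], building on Wehr and Aizenman [WA].

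## 2. Preliminaries

The constants $c,C>0$ depend only on $d$ and $F$ and may change from line to line. For an edge $e=\{y,y+\mathbf e_i\}$ we write $\underline e=y$. We quote three results.

* **(F1)** [CD, K] The function $g$ is a norm, and almost surely $T(0,y)=g(y)+o(|y|)$ as $|y|\to\infty$.
* **(F2)** [K, Proposition 5.8] There is $a>0$ such that, for all $j\ge 1$, the probability that some self-avoiding path from $0$ has at least $j$ edges and passage time less than $aj$ is at most $Ce^{-cj}$.
* **(F3)** [BK, Lemma 5.5] There is $\delta>0$ such that $\mathbb P\big(T(u,v)\le(F^-+\delta)|u-v|\big)\le Ce^{-c|u-v|}$ for all $u,v$.

By (F2), the passage time from a vertex to a nonempty set is almost surely attained by a self-avoiding path.

The endpoints of an edge $e$ are joined by $2d-1$ edge-disjoint paths of length at most $3$. Let $Y_e$ be the least of their passage times. Then $Y_e^{2d-1}$ is at most a product of independent integrable variables, so $Y_e\in L^{2d-1}$. Hence
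$$\|T(u,v)\|_{L^{2d-1}}\le C|u-v|. \tag{1}$$

### 2.1. Geodesics of bounded length

Put $A=\mathbb EY_e+1$ and fix an integer $\Lambda\ge\max\{3,A/a\}$. Let $x\in\mathbb Z^d\setminus\{0\}$ and $n=|x|$.

Let $\gamma_u$ minimize the passage time among self-avoiding paths from $u$ to $u+x$ with at most $\Lambda n$ edges. Ties are broken by a fixed order on sequences of steps. The family $(\gamma_u)$ is translation covariant, and $\gamma_u$ is determined by the edges within distance $\Lambda n$ of $u$. Set
$$X_u=T(\gamma_u),\qquad K=\mathbb EX_0-g(x),\qquad k=2\Lambda+5 .$$

**Lemma 4.** *We have $X_0\ge T(0,x)$ and $\mathbb E[X_0-T(0,x)]\le C$. Thus $D(x)\le K\le D(x)+C$.*

*Proof.* Let $\Sigma$ be the sum of $Y_e$ along a fixed path of $n$ edges from $0$ to $x$. Loop erasure gives $X_0\le\Sigma$. The $Y_e$ have a finite range of dependence, so $\operatorname{Var}\Sigma\le Cn$.

On $\{\Sigma\ge An\}$ we have $\Sigma-\mathbb E\Sigma\ge n$, and hence $\Sigma\le A(\Sigma-\mathbb E\Sigma)^2/n$. Therefore $\mathbb E[\Sigma;\Sigma\ge An]\le C$.

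If $\Sigma<An$ and $X_0\ne T(0,x)$, then a self-avoiding geodesic from $0$ to $x$ has more than $\Lambda n$ edges and passage time less than $a\Lambda n$. By (F2), this case contributes at most $Cne^{-cn}$. ∎

### 2.2. Influences and slow vertices

Let $b=F^-+\delta/2$ and $p=\mathbb P(\tau_e\le b)$. Then $p>0$, and $p<1$ by (F3). Realize the weights as $\tau_e=\tau_e^{\eta_e}$, using independent variables with the following laws:

* $\eta_e\in\{0,1\}$ and $\mathbb P(\eta_e=0)=p$;
* $\tau^0_e$ has the law $F$ conditioned on $[0,b]$;
* $\tau^1_e$ has the law $F$ conditioned on $(b,\infty)$.

For an integrable function $f$ of the weights, let $\nabla_ef$ be its value with $\eta_e=1$ minus its value with $\eta_e=0$. Let $I_e(f)=\mathbb E\nabla_ef$. Then
$$\operatorname{Cov}(f,\eta_e)=p(1-p)I_e(f),\qquad \sum_eI_e(f)^2\le C\,\mathbb Ef^2, \tag{2}$$
where the second statement is Bessel's inequality.

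For an integer $h\ge1$, call a vertex $y$ *$h$-slow* if $T(y,v)>(F^-+\delta)h$ for all $v$ with $|v-y|=h$. This event is determined by the edges within distance $h$ of $y$, because a walk can be stopped when it first reaches distance $h$. By (F3),
$$\mathbb P(y\text{ is not $h$-slow})\le Ce^{-ch}. \tag{3}$$

**Lemma 5.** *Let $H\subset\mathbb Z^d$ and $L\in\mathbb N\cup\{\infty\}$. Suppose that the set $\mathcal P$ of walks from $0$ to $H$ with at most $L$ edges is nonempty. Let $f=\min_{\pi\in\mathcal P}T(\pi)$, and let $\gamma$ be a self-avoiding minimizer, chosen as a measurable function of the weights.*

*(a) For every edge $e$, $\ 0\le I_e(f)\le C\,\mathbb P(e\in\gamma)$.*

*(b) If $|y|\ge h$, then*
$$\mathbb P\Big(y\text{ is $h$-slow and lies on some }\pi\in\mathcal P\text{ with }T(\pi)\le f+\tfrac{\delta h}2-1\Big)\le e^{Ch}\sum_{e:\,|\underline e-y|\le h}I_e(f).$$

*Proof.* (a) We have $0\le\nabla_ef\le\tau_e^1\mathbf 1\{e\in\gamma\text{ when }\eta_e\text{ is set to }0\}$. The two factors are independent, and the indicator has mean at most $\mathbb P(e\in\gamma)/p$.

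(b) For each $v$ with $|v-y|=h$, fix a path $\pi_v$ of $h$ edges from $v$ to $y$. Let $f^v\le f$ be the value of $f$ after setting $\eta_e=0$ on $\pi_v$. Make these changes one edge at a time. The expected decrease at the edge $e$ is at most the expectation of $\nabla_e f\ge0$ conditioned on an event of probability at least $p^h$. Thus
$$\mathbb E[f-f^v]\le p^{-h}\sum_{e\in\pi_v}I_e(f).$$

On the event in (b), the walk $\pi$ has a portion that runs from some such $v$ to $y$. This portion has at least $h$ edges and passage time greater than $(F^-+\delta)h$. Replacing it by $\pi_v$ gives another walk in $\mathcal P$. After the weights are lowered, that walk has passage time at most $T(\pi)-\delta h/2\le f-1$. So $f-f^v\ge1$ for some $v$. Markov's inequality and a sum over $v$ finish the proof. ∎

## 3. A cocycle with few almost optimal endpoints

**Proposition 6.** *Fix $x\in\mathbb Z^d\setminus\{0\}$. On some probability space there are i.i.d. weights $\tau$ with law $F$ and a field $B:\mathbb Z^d\times\mathbb Z^d\to\mathbb R$, jointly stationary under translations, such that*
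$$B(u,v)+B(v,w)=B(u,w),\qquad |B(u,v)|\le T(u,v),\qquad \mathbb EB(0,x)\ge g(x). \tag{4}$$
*Moreover, put $R=T-B$ and*
$$\rho_h(y)=\mathbb P\big(R(0,y)<\tfrac{\delta h}2-1,\ y\text{ is $h$-slow}\big).$$
*Then, for all integers $h,L\ge1$ and with $C$ independent of $x$,*
$$\sum_{|y|\le L}\rho_h(y)\le e^{Ch}L,\qquad \sum_{|y|\le L}\rho_h(y)^2\le e^{Ch}L^{2/3}. \tag{5}$$

*Proof.* **Step 1: construction.** Choose a linear functional $\ell\le g$ with $\ell(x)=g(x)$. Let $\Phi_s(u)$ be the passage time from $u$ to $\{y\in\mathbb Z^d:\ell(y)\ge s\}$, and let $\phi(s)=\mathbb E\Phi_s(0)$. Then $\phi(s)=0$ for $s\le0$, and $\mathbb E\Phi_s(u)=\phi(s-\ell(u))$. By (F1) and Fatou's lemma, $\liminf_{s\to\infty}\phi(s)/s\ge1$.

Let $S$ be uniform on $[0,N]$ and independent of the weights. Put $B_N(u,v)=\Phi_S(u)-\Phi_S(v)$. This field has the first two properties in (4), and
$$\mathbb EB_N(0,x)=\frac1N\int_{N-g(x)}^N\phi(s)\,ds\ge g(x)-o(1)\qquad(N\to\infty).$$
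Also put $q_N(e)=N^{-1}\int_0^NI_e(\Phi_s(0))\,ds$. By Lemma 5(a), the integrand lies in $[0,C]$.

Pass to a subsequence along which $(\tau,T,B_N)$ converges in law, in the product topology, to some $(\tau,T,B)$, and $q_N$ converges pointwise to some $q$. The law of $(\tau,T)$ does not depend on $N$, so in the limit $T$ is still the passage time for $\tau$.

Translation by $z$ amounts to replacing $S$ by $S-\ell(z)$. This changes the law by at most $|\ell(z)|/N$ in total variation, so the limit is stationary. The bound $|B_N|\le T$ gives uniform integrability, and (4) follows.

Put $\alpha(y)=\sum_{e:\underline e=y}q(e)$. The inequality $T(0,y)-B_N(0,y)<\delta h/2-1$ says that
$$T(0,y)+\Phi_S(y)<\Phi_S(0)+\delta h/2-1 .$$
We may therefore apply Lemma 5(b) to $f=\Phi_s(0)$ and average over $s$. The event defining $\rho_h(y)$ is open in the coordinates $(T,B)$, so the portmanteau theorem gives
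$$\rho_h(y)\le e^{Ch}\sum_{|v-y|\le h}\alpha(v)\qquad(|y|\ge h). \tag{6}$$

**Step 2: sums over cubes.** We claim that every lattice cube $\Box$ with $r^d$ vertices satisfies
$$\sum_{y\in\Box}\alpha(y)\le Cr. \tag{7}$$

Let $T_\Box=\max_{u,v\in\Box}T(u,v)$. To bound its mean, translate $\Box$ into $[0,2^J)^d$ with $2^J<2r$. For $u\in\Box$, let $u_j$ be $u$ rounded down to $2^j\mathbb Z^d$, so that $u_0=u$ and $u_J=0$. The pair $(u_j,u_{j+1})$ takes at most $2^{(J-j)d}$ values, and $|u_j-u_{j+1}|\le d2^j$. By (1),
$$\mathbb ET_\Box\le C\sum_{j<J}2^j\,2^{(J-j)d/(2d-1)}\le Cr .$$

Now take a self-avoiding geodesic for $\Phi_s(0)$. Its portion between its first and last visits to $\Box$ has passage time at most $T_\Box$. By (F2), this portion has at least $j$ edges with probability at most
$$\mathbb P(T_\Box\ge aj)+\min\{1,Cr^de^{-cj}\}.$$
Summing over $j$ shows that the geodesic has on average at most $Cr$ edges touching $\Box$. Lemma 5(a) gives (7).

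**Step 3: the square sum.** Let $z$ be a coordinate vector. Then $I_e(\Phi_s(z))=I_{e-z}(\Phi_{s-\ell(z)}(0))$ and $|\Phi_s(0)-\Phi_s(z)|\le T(0,z)$. By (1) and (2),
$$\sum_e\big[I_e(\Phi_s(0))-I_{e-z}(\Phi_{s-\ell(z)}(0))\big]^2\le C .$$
The average of the bracket over $s\in[0,N]$ is $q_N(e)-q_N(e-z)+O(1/N)$. Jensen's inequality and Fatou's lemma give $\sum_e(q(e)-q(e-z))^2\le C$. Hence
$$\sum_{|y-y'|=1}(\alpha(y)-\alpha(y'))^2\le C. \tag{8}$$

The discrete Poincaré inequality on a cube of side $r$ gives
$$\sum_{\Box}\alpha^2\le Cr^2\sum_{y,y'\in\Box,\ |y-y'|=1}(\alpha(y)-\alpha(y'))^2+r^{-d}\Big(\sum_\Box\alpha\Big)^2 .$$
By (7) and $d\ge2$, the last term is at most $Cr^{-1}\sum_\Box\alpha$. Take $r=\lceil L^{1/3}\rceil$, and tile by such cubes a cube of side at most $CL$ that contains $\{|y|\le L\}$. Using (8), and (7) for the large cube, we get
$$\sum_{|y|\le L}\alpha(y)^2\le Cr^2+CL/r\le CL^{2/3}. \tag{9}$$

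Now (5) follows from (6), (7), (9) and the Cauchy–Schwarz inequality. For the at most $(2h+1)^d$ vertices with $|y|<h$ we use $\rho_h\le1$. Powers of $h$ are absorbed into $e^{Ch}$. ∎

## 4. Proof of Theorem 1

Fix $x\neq0$, let $n=|x|$, and work on the space of Proposition 6. The function $R$ is nonnegative and satisfies the triangle inequality.

We will use the mass transport identity
$$\mathbb E\sum_u\mathcal F(0,u)=\mathbb E\sum_u\mathcal F(u,0).$$
It holds for every nonnegative translation covariant $\mathcal F$, since $\mathbb E\mathcal F(0,u)=\mathbb E\mathcal F(-u,0)$.

**Step 1: good vertices.** Let $\Delta(u)=X_u-B(u,u+x)$. Then $\Delta(u)\ge0$ and $\mathbb E\Delta(u)\le K$. If $v,w$ occur in this order on $\gamma_u$, then
$$R(v,w)\le R(u,v)+R(v,w)+R(w,u+x)\le\Delta(u). \tag{10}$$

Put $t=20(k+1)(K+1)$. By (3), we can choose an integer $h\le C(K+1)$ such that
$$\delta h/2-1>(k+3)t\qquad\text{and}\qquad\mathbb P(0\text{ is not $h$-slow})\le1/20.$$
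Call $u$ *good* if $\Delta(u+jx)\le t$ for all $0\le j\le k$ and $u+x$ is $h$-slow. By Markov's inequality, a given vertex fails to be good with probability at most $1/10$.

Define the random set
$$\mathcal N=\{v:\ |v|\le(k+4)n,\ \ R(0,v+x)<\delta h/2-1,\ \ v+x\text{ is $h$-slow}\}.$$
By (5),
$$\mathbb E\,\#\mathcal N\le e^{Ch}n. \tag{11}$$

**Step 2: switching between paths.** Let $S_u$ be the set of the first $n$ vertices of $\gamma_u$. Put
$$U_w=\{u:w\in S_u\},\qquad m_w=\#U_w\ge1.$$
Call $w$ a *hub* if $m_w\ge n/10$. Define the symmetric kernels
$$\bar Q(u,v)=\frac1n\sum_{w\in S_u\cap S_v}\frac1{m_w},\qquad Q(u,v)=\frac1n\sum_{\substack{w\in S_u\cap S_v\\ w\text{ a hub}}}\frac1{m_w}.$$
Both vanish when $|u-v|>2n$. The rows and columns of $\bar Q$ sum to $1$. Also $Q\le\bar Q$ and $Q\le10/n$. By mass transport,
$$\mathbb E\sum_v(\bar Q-Q)(0,v)=\frac1n\mathbb E\,\#\{w\in S_0:m_w<n/10\}=\frac1n\mathbb E[m_0;\,m_0<n/10]\le\frac1{10}. \tag{12}$$

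Given the environment, choose $u$ with law $\bar Q(0,\cdot)$, and then $v$ with law $\bar Q(u+kx,\cdot)$. For every nonnegative covariant field $\xi$, mass transport gives $\mathbb E\sum_u\bar Q(0,u)\xi(u)=\mathbb E\xi(0)$. So the environment $(\tau,B)$ has the same law when seen from each of $0$, $u$, $u+kx$ and $v$.

Requiring that $0,u,v$ be good therefore removes mass at most $3/10$. By (12), replacing the two kernels $\bar Q$ by $Q$ removes at most a further $2/10$. Hence
$$\mathbb E\sum_{u,v}\mathbf 1\{0,u,v\text{ good}\}\,Q(0,u)\,Q(u+kx,v)\ge\frac12. \tag{13}$$

Every $v$ that contributes to this sum belongs to $\mathcal N$. Indeed, $|v|\le(k+4)n$ and $v+x$ is $h$-slow. Moreover, there are $w\in S_0\cap S_u$ and $w'\in S_{u+kx}\cap S_v$, so (10) gives
$$\begin{aligned}R(0,v+x)&\le R(0,w)+R(w,u+x)+R(u+x,u+kx)+R(u+kx,w')+R(w',v+x)\\&\le(k+3)t .\end{aligned}$$

**Step 3: a second moment.** For a hub $w$, let $f_w$ equal $1/m_w$ on the set $\{u+kx:u\in U_w,\ u\text{ good}\}$, and $0$ elsewhere. By Step 2,
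$$\frac12\le\mathbb E\Big[\frac1n\sum_{\text{hubs }w\in S_0}\ \sum_{v\in\mathcal N}(Qf_w)(v)\Big].$$
The Cauchy–Schwarz inequality gives
$$\frac14\le\mathcal J\cdot\mathbb E\,\#\mathcal N,\qquad\text{where}\quad \mathcal J=\mathbb E\Big[\frac1n\sum_{\text{hubs }w\in S_0}\|Qf_w\|_{\ell^2}^2\Big]. \tag{14}$$

For a finitely supported function $f$, let $\bar f(w)$ be its average over $U_w$. Then $(Qf)(v)=n^{-1}\sum_{\text{hubs }w\in S_v}\bar f(w)$, and therefore
$$\|Qf\|_{\ell^2}^2\le\frac1n\sum_{\text{hubs }w}m_w\bar f(w)^2=\langle f,Qf\rangle .$$
It follows that $\mathcal J\le\mathbb E\sum_u\mathcal F(0,u)$, where
$$\mathcal F(y,u)=\frac1n\sum_{\text{hubs }w\in S_y\cap S_u}\frac1{m_w^2}\sum_{z\in U_w}\mathbf 1\{u,z\text{ good}\}\,Q(u+kx,z+kx).$$
In $\sum_y\mathcal F(y,0)$, the sum over $y\in U_w$ cancels one factor $1/m_w$. Mass transport thus gives
$$\mathcal J\le\sum_z\mathcal J_z,\qquad \mathcal J_z=\mathbb E\big[\mathbf 1\{0,z\text{ good}\}\,Q(0,z)\,Q(kx,z+kx)\big]. \tag{15}$$

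**Step 4: two bounds on $\mathcal J_z$.** Let $\nu(z)=\mathbb EQ(0,z)$. Then $\sum_z\nu(z)\le1$, $\nu\le10/n$, and $\nu$ is supported on $\{|z|\le2n\}$.

The row $Q(0,\cdot)$ is determined by the paths $\gamma_u$ with $|u|\le2n$, hence by the edges within distance $(\Lambda+2)n$ of $0$. Since $k>2(\Lambda+2)$, it is independent of $Q(kx,\cdot)$. Dropping the indicator in (15) gives
$$\mathcal J_z\le\nu(z)^2.$$

On the other hand, suppose that $0$ and $z$ are good and $Q(0,z)>0$. Then $z+x$ is $h$-slow, and $R(0,z+x)\le2t$ by (10). Hence
$$\mathcal J_z\le(10/n)^2\rho_h(z+x).$$

Take the geometric mean of these two bounds, and then apply Hölder's inequality and (5):
$$\mathcal J\le\frac{10}n\sum_z\nu(z)\rho_h(z+x)^{1/2}\le\frac{10}n\Big(\frac{10}n\sum_{|y|\le3n}\rho_h(y)^2\Big)^{1/4}\le e^{Ch}n^{-13/12}.$$

Together with (11) and (14), this gives $1/4\le e^{Ch}n^{-1/12}$. Since $h\le C(K+1)$, Lemma 4 yields
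$$D(x)\ge c\log|x|-C\qquad\text{for all }x\ne0.$$
This proves the theorem for large $|x|$. For each of the finitely many remaining $x\neq0$, subadditivity gives $D(x)\ge D(jx)/j>0$ for large $j$. Decreasing $c$ completes the proof. ∎

## 5. Proof of Theorem 2

Let $d=2$. By lattice symmetry we may assume that $x=(x_1,x_2)$ with $x_1\ge|x_2|$, so that $n/2\le x_1\le n$. By Theorem 1 we may assume that $n$ is large. Theorem 1 and Lemma 4 also give
$$K+1\le CD(x). \tag{16}$$

Define the *height* of $y$ by $\psi(y)=y_2-y_1x_2/x_1$. Then $\psi(x)=0$ and $|\psi(y)|\le|y|$. The set $\mathcal V=\{v\in\mathbb Z^2:0\le v_1<x_1\}$ is a fundamental domain for translation by $x$.

The *lane* $\Gamma_u$ is the bi-infinite walk obtained by concatenating the paths $\gamma_{u+jx}$, $j\in\mathbb Z$. Put $M=10k$ and $\kappa_0=1/(4M)$, and define
$$\kappa(v)=\mathbb P(\gamma_v\text{ and }\Gamma_0\text{ share a vertex}),\qquad W=\max\{|\psi(v)|:v\in\mathcal V,\ \kappa(v)\ge\kappa_0\}.$$
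We have $\kappa(0)=1$, and $\kappa(v)=0$ when $|\psi(v)|>2\Lambda n$. So the maximum is attained at some $v^*$, and $|v^*|\le Cn$.

By the *slab $[r,r']$* we mean the set of edges contained in $[rx_1,r'x_1]\times\mathbb R$. We will use two locality facts.

* For $v\in\mathcal V$, the path $\gamma_{v+jx}$ lies in the slab $[j-k,j+k]$ and is determined by the weights there.
* Let $E_j$ be the event that $\gamma_{v^*+jx}$ meets $\Gamma_0$. It has probability $\kappa(v^*)$. On $E_j$, select by a fixed rule an index $i$ and a common vertex of $\gamma_{v^*+jx}$ and $\gamma_{ix}$. Necessarily $|i-j|\le2k$. So the event and the selection are determined by the slab $[j-3k,j+3k]$.

### 5.1. Changing lanes

**Lemma 7.** *There is a constant $c_0\in(0,1]$ such that $\omega_x(c_0W)\le K$.*

*Proof.* Write $v=v^*$ and $\kappa=\kappa(v^*)$. Consider the part of $\Gamma_0$ from $0$ to $2Mx$ and the part of $\Gamma_v$ from $v$ to $v+2Mx$. On $E_M$, exchange their tails at the selected common vertex. Off $E_M$, leave them unchanged.

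This gives a walk $\Pi^+$ from $0$ with displacement $2Mx+v\mathbf 1_{E_M}$, and a walk $\Pi^-$ from $v$ with displacement $2Mx-v\mathbf 1_{E_M}$. The exchange preserves the total passage time, so
$$\mathbb ET(\Pi^+)+\mathbb ET(\Pi^-)=4M(g(x)+K). \tag{17}$$
The two walks and their passage times are determined by the slab $[-k,2M+k]$. The event $E_M$ is determined by the slab $[7k,13k]$.

Fix a sign and iterate the construction. Start with $u_0=0$. Let $\xi_i$ and $\Pi_i^\pm$ be the versions of $\mathbf 1_{E_M}$ and $\Pi^\pm$ constructed with $u_i$ as origin, and put
$$u_{i+1}=u_i+2Mx\pm\xi_iv.$$
Each step advances the first coordinate by at least $(20k-1)x_1$. So the event that $\xi_0,\dots,\xi_{i-1}$ take given values depends only on edges at least $(7k-1)x_1$ to the left of the resulting point $u_i$. The construction at $u_i$ uses none of these edges. Thus the $\xi_i$ are i.i.d. with mean $\kappa$, and $\mathbb ET(\Pi_i^\pm)=\mathbb ET(\Pi^\pm)$.

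The walks $\Pi_0^\pm,\dots,\Pi_{m-1}^\pm$ concatenate to a walk from a fixed vertex with displacement $u_m$. Almost surely $u_m/m\to2Mx\pm\kappa v$. By (F1) and Fatou's lemma,
$$g(2Mx\pm\kappa v)\le\mathbb ET(\Pi^\pm).$$
By (17) and convexity,
$$g(x+\lambda v)+g(x-\lambda v)\le2g(x)+2K\qquad\text{for }0\le\lambda\le\kappa_0/(2M).$$

Write $v=tx+wx^\perp$. Then $|t|\le C$ and $|w|=x_1W/\|x\|\ge W/2$. Fix a constant $\lambda>0$ in the above range that is small enough to ensure $\lambda|t|\le1$. We have
$$2x\pm\lambda wx^\perp=(x\pm\lambda v)+(1\mp\lambda t)x.$$
The triangle inequality now gives $g(2x+\lambda wx^\perp)+g(2x-\lambda wx^\perp)\le4g(x)+2K$. That is, $\omega_x(\lambda|w|/2)\le K$. Take $c_0=\lambda/4$. ∎

### 5.2. Many vertices lie in a strip of width of order $W$

**Lemma 8.** $\mathbb E\,\#\{y\in\gamma_0:|\psi(y)|\le W+1\}\ge n/4$.

*Proof.* Let $\sigma(y)\in\{0,1\}$ be the parity of the number of traversals by $\Gamma_0$ of the edges $\{(y_1,j),(y_1+1,j)\}$ with $j>y_2$. This number is finite. The lane runs from left to right at heights in $[-\Lambda n,\Lambda n]$. Hence $\sigma(y)=0$ if $\psi(y)>\Lambda n$, and $\sigma(y)=1$ if $\psi(y)<-\Lambda n$. Moreover,
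$$\sigma(y)\ne\sigma(y+\mathbf e_i)\quad\Longrightarrow\quad y+\mathbf e_i\in\Gamma_0. \tag{18}$$
For $i=2$ this is immediate. For $i=1$, note that $\Gamma_0$ crosses the edge boundary of $\{(y_1+1,j):j>y_2\}$ an even number of times. That boundary consists of the edges counted in $\sigma(y)$, those counted in $\sigma(y+\mathbf e_1)$, and one edge incident to $y+\mathbf e_1$.

Let $y\in\mathcal V$ and $\beta(y)=\mathbb P(\sigma(y)=1)$. The variable $\sigma(y)$ is determined by the slab $[-2k,2k+1]$, so $\sigma(y+Mx)$ is an independent copy of it. If the two differ, then by (18) one of $\gamma_y,\dots,\gamma_{y+(M-1)x}$ meets $\Gamma_0$. Hence
$$2\beta(y)(1-\beta(y))\le M\kappa(y).$$

Suppose that $|\psi(y)|>W$. Then $\kappa(y)<\kappa_0$, so $\beta(y)\notin[1/4,3/4]$. By (18) we also have
$$|\beta(y)-\beta(y-\mathbf e_2)|\le\mathbb P(y\in\Gamma_0)\le\kappa(y)<1/2 .$$
So $\beta$ cannot jump across $[1/4,3/4]$ along the part of a column with $\psi>W$, or along the part with $\psi<-W$. Comparing with its values far above and far below, we get $\beta(y)<1/4$ when $\psi(y)>W$, and $\beta(y)>3/4$ when $\psi(y)<-W$.

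In each of the $x_1$ columns of $\mathcal V$, take the lowest vertex with $\psi>W$ and the highest vertex with $\psi<-W$. Their parities differ with probability at least $1/2$. In that case, by (18), $\Gamma_0$ visits the column at a vertex with $|\psi|\le W+1$. Therefore
$$\sum_{y\in\mathcal V,\ |\psi(y)|\le W+1}\mathbb P(y\in\Gamma_0)\ge x_1/2\ge n/4 .$$
Since $\mathbb P(y\in\Gamma_0)\le\sum_j\mathbb P(y-jx\in\gamma_0)$, the lemma follows. ∎

Put $\bar W=\max\{W,1\}$, and define a measure on $\mathbb R$ by
$$\mu(J)=\sum_{e:\ \psi(\underline e)\in J}I_e(X_0).$$

**Lemma 9.** *There are two adjacent half-open intervals of length $\bar W$ whose $\mu$-measures differ by at least $cn$.*

*Proof.* We first show that $\gamma_0$ has few vertices that are not $h$-slow, if $h$ is a large constant.

Suppose that it has at least $n/10$ such vertices. Then we can select $j=\lceil n/(10(4h+1)^2)\rceil$ of them at mutual distances greater than $2h$. List them in their order along $\gamma_0$ as $y^1,\dots,y^j$, and put $y^0=0$. They satisfy $\sum_i|y^i-y^{i-1}|\le\Lambda n$. The number of sequences with this property is at most
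$$4^j\binom{\Lambda n+2j}{2j}\le(Ch^4)^j.$$
Slowness is independent at vertices more than $2h$ apart. By (3), the probability of our supposition is at most $(Ch^4e^{-ch})^j$. Fix a constant $h\ge2/\delta$ for which this is at most $2^{-j}$.

By Lemma 8, the expected number of $h$-slow vertices $y\in\gamma_0$ with $|y|\ge h$ and $|\psi(y)|\le W+1$ is at least
$$n/4-n/10-(\Lambda n+1)2^{-j}-(2h+1)^2\ge n/10$$
for large $n$. Sum Lemma 5(b), with $f=X_0$, over all $y$ with $|y|\ge h$ and $|\psi(y)|\le W+1$. This gives
$$\mu([-W-1-h,\,W+1+h])\ge cn .$$

A bounded number of the intervals $J_i=[i\bar W,(i+1)\bar W)$ cover this set. So $\mu(J_i)\ge c_1n$ for some $i$ and some constant $c_1>0$. By Lemma 5(a), $\mu(\mathbb R)\le Cn$. Hence, within a bounded number of steps from $J_i$, there is an interval of measure less than $c_1n/2$. One of these steps changes the measure by at least $cn$. ∎

### 5.3. Comparing two lanes

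Let $v=v^*$ if $W\ge1$, and $v=\mathbf e_2$ otherwise. In both cases $v\in\mathcal V$ and $|\psi(v)|=\bar W$. By Lemma 9 there is a half-open interval $J$ of length $\bar W$ with
$$|\mu(J)-\mu(J-\psi(v))|\ge cn. \tag{19}$$
Let $V$ be the set of edges $e$ with $\underline e\in\mathcal V$ and $\psi(\underline e)\in J$. It lies in the slab $[0,1]$, and its size $N$ satisfies $1\le N\le4n\bar W$. Put
$$Z=\sum_{j=-2M}^{2M-1}(X_{jx}-X_{v+jx}).$$
Let $Z'$ be the value of $Z$ after the weights in $V$ are resampled independently. Resampling can affect the paths $\gamma_{jx}$ and $\gamma_{v+jx}$, or their passage times, only when $-k\le j\le k+1$.

**Lemma 10.** $\mathbb E|Z-Z'|\le C(K+1)$.

*Proof.* If $W<1$, then $v=\mathbf e_2$. Lemma 4 and the triangle inequality give $\mathbb E|X_{jx}-X_{v+jx}|\le C$, which suffices.

Now let $v=v^*$. The event $E=E_{-M}\cap E_M$ has probability $\kappa(v^*)^2\ge\kappa_0^2$. This event and its selections are determined by the slabs $[-13k,-7k]$ and $[7k,13k]$.

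On $E$, let $y^-,y^+$ be the two selected vertices. Let $\pi_0$ and $\pi_v$ be the portions of $\Gamma_0$ and $\Gamma_v$ between the selected visits to $y^-$ and $y^+$. Replacing $\pi_0$ by a geodesic shows that
$$0\le T(\pi_0)-T(y^-,y^+)\le\sum_{j=-2M}^{2M-1}X_{jx}-T(-2Mx,2Mx).$$
The right side is always nonnegative. Its mean is at most $4MK$, because $\mathbb ET(-2Mx,2Mx)\ge4Mg(x)$. The same argument applies to $\pi_v$. So the variable
$$U=\mathbf 1_E\,(T(\pi_0)-T(\pi_v))$$
satisfies $\mathbb E|U|\le8MK$.

Let $U'$ be the value of $U$ after resampling. It has the same law as $U$. Resampling changes neither $E$ nor the selections, and $\pi_0$ and $\pi_v$ contain in full the pieces of their lanes with $-k\le j\le k+1$. Hence
$$U-U'=\mathbf 1_E\,(Z-Z').$$
Finally, $Z-Z'$ is determined by the old and new weights in the slab $[-2k,2k+1]$, so it is independent of $E$. Thus $\kappa_0^2\,\mathbb E|Z-Z'|\le\mathbb E|U-U'|\le16MK$. ∎

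**Lemma 11.** $\mathbb E|Z-Z'|\ge c\sqrt{n/\bar W}$.

*Proof.* Let $G=\#\{e\in V:\eta_e=0\}$, a binomial variable with parameters $N$ and $p$. Put $f(i)=\mathbb E[Z\mid G=i]$ and
$$Y=f(G)-\mathbb EZ=\mathbb E[Z-Z'\mid G].$$
Then $\mathbb E|Z-Z'|\ge\mathbb E|Y|$. We bound the second moment of $Y$ from below and its fourth moment from above.

As $e$ ranges over $V$ and $j$ over $\mathbb Z$, the edge $e-jx$ runs exactly once through all edges whose base point has height in $J$. By translation invariance,
$$\sum_{e\in V}I_e(Z)=\mu(J)-\mu(J-\psi(v)).$$
By (2) and (19), $|\operatorname{Cov}(Y,G)|=|\operatorname{Cov}(Z,G)|\ge cn$. Hence
$$\|Y\|_{L^2}\ge cn/\sqrt N. \tag{20}$$

Next, take a configuration conditioned on $G=i\ge1$. Choose uniformly one of the $i$ edges $e\in V$ with $\eta_e=0$, and set $\eta_e=1$. The result has the law conditioned on $G=i-1$.

Under this change, each $X_u$ increases by an amount between $0$ and $\tau_e^1\mathbf 1\{e\in\gamma_u\}$, where $\gamma_u$ is the path before the change. The chosen edge lies on $\gamma_u$ with probability at most $\Lambda n/i$, and $\tau_e^1$ is independent of that event. Since $Z$ has $8M$ terms,
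$$|f(i)-f(i-1)|\le Cn/i .$$

Let $i_0=\lceil pN\rceil$. If $G\ge pN/2$, then $|f(G)-f(i_0)|\le Cn|G-i_0|/N$. The event $G<pN/2$ has probability at most $e^{-cN}$, and on it $|f(G)-f(i_0)|\le CnN$. Since $\|G-i_0\|_{L^4}\le C\sqrt N$, we obtain
$$\|Y\|_{L^4}\le2\|f(G)-f(i_0)\|_{L^4}\le Cn/\sqrt N. \tag{21}$$

Hölder's inequality, (20) and (21) give
$$\mathbb E|Y|\ge\frac{\|Y\|_{L^2}^3}{\|Y\|_{L^4}^2}\ge\frac{cn}{\sqrt N}\ge c\sqrt{n/\bar W}.\qquad∎$$

*Proof of Theorem 2.* Let $s\ge1$. If $c_0W\ge s$, then Lemma 7 gives $K\ge\omega_x(s)$. Otherwise $\bar W\le s/c_0$, and Lemmas 10 and 11 give $K+1\ge c\sqrt{n/s}$. In both cases (16) completes the proof. ∎

## 6. Consequences

*Proof of Corollary 3.* Let $\theta$ be curved, and let $x$ be within distance $2$ of $r\theta$, with $n=|x|$ large. Then $r$ is comparable to $n$, and we may choose $x^\perp=\theta^\perp+O(1/n)$. Take $s=n^{3/5}$. Since $g$ is Lipschitz and homogeneous,
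$$\omega_x(s)\ge r\,\omega_\theta(s/r)-C\ge c_\theta n^{1/5}.$$
Also $\sqrt{n/s}=n^{1/5}$, so Theorem 2 gives the bound. Theorem 1 covers bounded $x$.

To find a curved direction, let $\theta$ minimize $g$ on the Euclidean unit circle. Then $g(y)\ge g(\theta)\|y\|$ for all $y$, so
$$\omega_\theta(s)\ge2g(\theta)\big(\sqrt{1+s^2}-1\big).$$
Thus $\theta$ is curved. Finally, for every $n$ there is a lattice point with $|x|=n$ within distance $2$ of the ray $\mathbb R_+\theta$. ∎

**Corners.** If the planar limit shape has a corner in direction $\theta$, then $\omega_\theta(s)\ge c_\theta s$ for small $s$. The same proof with $s=n^{1/3}$ gives $D(x)\ge c_\theta|x|^{1/3}$ along that ray.

**The non-random shape fluctuation.** Let $\mathcal G(t)=\{y\in\mathbb R^d:\mathbb ET(0,[y])\le t\}$. Nakajima [N] showed that $\mathcal G(t)$ deviates from $\{g\le t\}$ by at least $c(\log\log t)^{1/d}$ in cones around the directions he considers. Since $\mathbb ET(0,[y])\ge g(y)-C+D([y])$, our results give the following for all large $t$ and all $y$ with $g(y)=1$.

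* In every dimension and every direction, $(t-c\log t)\,y\notin\mathcal G(t)$.
* If $d=2$ and $y/\|y\|$ is curved, then $(t-c_y\,t^{1/5})\,y\notin\mathcal G(t)$, where the threshold on $t$ may also depend on $y$.
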